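\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ez}{\epsilon}
\newcommand{\ub}{\underline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\err}{\mathfrak r}

\begin{document}

\title{Almost global solutions and nonlinear instability for the Einstein vacuum equations on $\R^{1+2}\times\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}
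\maketitle

\noindent{\bf Abstract}\ \ Near the flat Kaluza-Klein spacetime $\R^{1+2}\times\T$, the Einstein vacuum equations form a quasilinear wave-Klein-Gordon system in two space dimensions. This spacetime is known to be stable under perturbations which are invariant along the circle. We prove that it is nonlinearly unstable without this invariance, in the sense that small perturbations do not keep their linear decay. For localized data of size $\ez$ which are even in the circle variable, we construct the solution and compute its curvature up to time $\exp(T/\ez^2)$, for all $T$ below an explicit constant $T_*$. This constant is finite whenever the linearized curvature depends on the circle variable. As $T\to T_*$ the gravitational waves focus, and the curvature exceeds its linear size by an arbitrarily large factor. The rescaled perturbation reaches a size independent of $\ez$ at time $\exp((T_*+o(1))/\ez^2)$.

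\section{Introduction}\label{sI}

We study the Einstein vacuum equations
\begin{equation}\label{EVE}
\mathrm{Ric}(g)=0
\end{equation}
for metrics close to
\[
g_0=-dt^2+dx_1^2+dx_2^2+dz^2,\qquad (t,x,z)\in\R^{1+2}\times\T,\quad \T=\R/2\pi\mathbb Z.
\]
In wave coordinates, the mean of $g$ in $z$ solves wave equations on $\R^{1+2}$, and its $n$-th Fourier mode solves Klein-Gordon equations of mass $|n|$. Thus \eqref{EVE} is a strongly coupled quasilinear wave-Klein-Gordon system in two space dimensions.

Let $(r,\omega)$ be polar coordinates for $x$ and fix $r_0\ge1$. A family $(\mathfrak g_\ez,\mathfrak k_\ez)$ of smooth solutions of the vacuum constraints on $\{t=2r_0\}$ is called \emph{admissible} if the following hold.
\begin{itemize}
\item[(D1)] $(\mathfrak g_\ez,\mathfrak k_\ez)=(dx^2+dz^2,0)+\ez(\mathfrak g^{(1)},\mathfrak k^{(1)})+O(\ez^2)$ in $C^j_{loc}$ for every $j$, and $(\mathfrak g^{(1)},\mathfrak k^{(1)})$ is supported in $\{r\le r_0\}$.
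\item[(D2)] For $r\ge r_0$ we have $\mathfrak k_\ez=0$ and $\mathfrak g_\ez=dr^2+(1+a_\ez)^2r^2d\omega^2+dz^2$ with a constant $a_\ez$.
\item[(D3)] The data are invariant under $z\mapsto-z$.
\end{itemize}
The flat cone in (D2) plays the role of a Schwarzschild exterior. No continuous symmetry is assumed. Proposition \ref{propdata} provides a large class of admissible families.

Throughout, $A\lesssim B$ means $A\le CB$ with $C$ independent of $\ez$ and of time. Constants may depend on the family of data, and any further dependence is shown by a subscript.

We recall some earlier work. Small data global existence for wave-Klein-Gordon systems in $\R^{1+3}$ goes back to Georgiev \cite{Geo} and Katayama \cite{Kat}. This theory led to the stability of Minkowski space for the Einstein-Klein-Gordon equations \cite{LM,Wa,IP}. In $\R^{1+2}$, systems with null nonlinearities were treated by Ma \cite{Ma}, Stingo \cite{St}, Ifrim-Stingo \cite{IS}, Dong-Ma-Yuan \cite{DMY} and Zhang \cite{Zh}, among others. The last paper, which is our starting point, proves global existence, linear decay and scattering for a strongly coupled quasilinear system under the null condition. Hou-Tao-Yin \cite{HTY} obtained global existence and scattering for quasilinear wave systems on $\R^2\times\T$ under null conditions. General relativity is a stated motivation for the two-dimensional theory; see \cite{Ma,IS}.

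For \eqref{EVE} itself, Huneau \cite{Hu} proved that $g_0$ is globally stable under small localized perturbations independent of $z$. The proof is written in the polarized case, and no Klein-Gordon modes are present. Without symmetry, Andersson-Blue-Wyatt-Yau \cite{ABWY} proved the stability of product spacetimes with many noncompact dimensions, and Huneau-Stingo-Wyatt \cite{HSW} proved the stability of $\R^{1+3}\times\T$. To our knowledge the long time behavior of $z$-dependent perturbations of $\R^{1+2}\times\T$ was not known. We show that it differs from that in all the results above.

Some notation is needed for the statement. Let $R^{(1)}$ be the linearized curvature of the solution of the linearized equations with data $(\mathfrak g^{(1)},\mathfrak k^{(1)})$. It is gauge independent, and its Cartesian components solve the flat wave equation. Inside the light cone write $(t,x)=sy$, where $s=\sqrt{t^2-r^2}$ and $y$ lies on the unit hyperboloid $\mathbb H^2$. Let $\alpha^{(1)}$ be the endomorphism of $T_y\mathbb H^2$ induced by $R^{(1)}(\cdot,\partial_s+\partial_z)(\partial_s+\partial_z)$. We shall see that there is a bounded \emph{radiation field} $A(\xi,y)$, which is $2\pi$-periodic with mean zero in $\xi$, such that
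\begin{equation}\label{rad}
s\,\alpha^{(1)}(sy,z)+2\partial_\xi A(s+z,y)\longrightarrow0\quad\text{uniformly as }s\to\infty .
\end{equation}
We set
\begin{equation}\label{Tstar}
\varrho_0(y)=\frac1{2\pi}\int_0^{2\pi}|A(\xi,y)|^2d\xi,\qquad T_*=\frac1{\sup\varrho_0}\in(0,\infty].
\end{equation}

Let $(M_\ez,g)$ be the maximal future development of the data. Let $\mathcal K=R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}$ be its Kretschmann scalar and $d$ the Lorentzian distance to the initial slice. In Section \ref{sP} we construct coordinates $(s,z,y)$ on $M_\ez$, starting from $s=s_0:=3r_0$, such that $s\pm z$ are optical functions. We denote by $U$ the deviation of the rescaled connection coefficients of this double null foliation from their flat values; see \eqref{defU}.

\begin{thm}\label{thm1}
Consider \eqref{EVE} with an admissible family of data. Then $T_*<\infty$ if and only if $\partial_zR^{(1)}\not\equiv0$, and the following hold.
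\begin{itemize}
\item[i)] (Almost global existence.) Let $0<T<T_*$. For small $\ez$ the foliation exists for $s_0\le s\le e^{T/\ez^2}$, and there
\[
\|U(s)\|_{H^4}+s\,|\mathrm{Riem}(g)|\lesssim_T\ez .
\]
On $\{z=0\}$ we have, as $\ez\to0$, uniformly in $y$ and in $\ez^{-1}\le s\le e^{T/\ez^2}$,
\begin{equation}\label{profile}
\frac{s^2\mathcal K}{\ez^2}=\frac{8\,|\partial_\xi A(s,y)|^2}{1-\ez^2\varrho_0(y)\log s}+o(1).
\end{equation}
\item[ii)] (Failure of linear decay.) If $\partial_zR^{(1)}\not\equiv0$, then
\[
\lim_{\ez\to0}\ \ez^{-2}\sup_{M_\ez}d^2|\mathcal K|=+\infty .
\]
\item[iii)] (Instability and its time scale.) If $\partial_zR^{(1)}\not\equiv0$, then for every sufficiently small fixed $\nu>0$ and all small $\ez$, the foliation exists up to a first time $s_\ez<\infty$ at which $\|U(s_\ez)\|_{H^4}=\nu$, and
\[
\lim_{\ez\to0}\ez^2\log s_\ez=T_* .
\]
\end{itemize}
\end{thm}

Part ii) involves no choice of gauge. It rules out the bound $|\mathcal K|\lesssim\ez^2d^{-2}$ that the $t^{-1}$ decay of Klein-Gordon modes would give. The theorem does not assert that a singularity forms, and we do not describe the solution after the time $s_\ez$. We also do not treat data without the discrete symmetry (D3).

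\medskip
\noindent{\bf Difficulties and key ideas.} At late times the Klein-Gordon modes form two trains of gravitational waves which run around the circle in opposite directions. Antiparallel beams of radiation attract each other \cite{TEP}. A null geodesic travelling with one train crosses the other again and again, and sees a shear of size $\ez/s$. In the Raychaudhuri equation this has a total effect $\ez^2\log s$. We show that the rescaled energy density $\varrho$ of the waves obeys $s\partial_s\varrho\approx\varrho^2$. The same law governs aggregation under a Newtonian potential \cite{BLL}. There are three difficulties.

First, the phases of the waves differ from the flat ones by about $\ez^2s$, so the Minkowski vector fields cannot be used. We work in a double null foliation which winds around the circle. After rescaling, some curvature components are as large as $\ez s$. The renormalized curvature of Luk-Rodnianski \cite{LR1} avoids them. The null derivatives of the lapse are equally large, and we avoid them by using the null expansions as weights. This gives a bound $\ez s^{C_0}$ at every order $N$, with $C_0$ independent of $N$. By interpolation, we may then lose any fixed number of derivatives in terms which gain a power of $s$.

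Second, the foliation has oscillations of its own. They do not decay and are as large as the waves. We remove them by a nonlinear transform built from the expansions, and then average. The result is an Einstein-null dust system with errors $O(s^{-1/3})$. Such effective equations originate in \cite{Is,CB,Bu}. Luk-Rodnianski \cite{LR2} justified them locally in time in a double null gauge. Here they are needed for a length $\ez^{-2}$ of the rescaled time $\log s$.

Third, the reduced system has to be controlled up to $T_*$ with no loss of derivatives. We commute with the time derivative and use elliptic estimates, as is done for dust in \cite{HS}. We then use the spectral gap of the hyperbolic plane and a logarithmic estimate of Beale-Kato-Majda type \cite{BKM}.

Section \ref{sP} contains the geometric setting, some inequalities and the construction of data. Section \ref{sE} contains the top order estimate, the nonlinear transforms and the estimates for the reduced system. Part i) of Theorem \ref{thm1} is proved in Section \ref{sM}, and parts ii) and iii) in Section \ref{sU}.

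\section{Preliminaries}\label{sP}

\subsection{Notations}

Solve \eqref{EVE} in the wave gauge relative to a $z$-independent, reflection invariant metric which is $O(\ez^2)$-close to $g_0$ and equals $-dt^2+\mathfrak g_\ez$ for $r\ge r_0$. By Cauchy stability \cite[Chapter 7]{HE}, on every bounded time interval the solution exists for small $\ez$, and
\begin{equation}\label{cauchy}
g=g_0+\ez g^{(1)}+O(\ez^2)
\end{equation}
with all derivatives. In $\{r\ge t-r_0\}$ the solution is the flat cone, for all $t$. The hypersurface $\mathcal H=\{t^2-r^2=s_0^2\}$ enters this region at $t=5r_0$. Hence it lies in $M_\ez$ and is spacelike.

Let $u,\ub u$ be the optical functions, increasing to the future, with $u=(s_0-z)/2$ and $\ub u=(s_0+z)/2$ on $\mathcal H$. They are defined on the cover where $z\in\R$. From now on
\[
s=u+\ub u,\qquad z=\ub u-u\in\T,\qquad\tau=\log s,\qquad \tau_0=\log s_0 .
\]
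Define $\Omega>0$ by $2\Omega^2g^{-1}(du,d\ub u)=-1$, and put $L=-2\Omega^2\operatorname{grad}u$ and $\ub L=-2\Omega^2\operatorname{grad}\ub u$. Then $Ls=\ub Ls=Lz=-\ub Lz=1$. The level surfaces $\Sigma_{s,z}$ are diffeomorphic to $\R^2$. We write their induced metric as $s^2\gamma$, and let $\nabla$ and $K$ be the connection and Gauss curvature of $\gamma$. With $\mathbf D$ the connection of $g$, and $Y$ tangent to $\Sigma_{s,z}$, set
\[
X(Y)=s(\mathbf D_YL)^{\rm tan},\qquad\theta=\tr X,\qquad\eta(Y)=\frac{g(\mathbf D_{\ub L}L,Y)}{2\Omega^2},\qquad\alpha(Y)=(R(Y,L)L)^{\rm tan}.
\]
The \emph{conjugate} quantities $\ub X,\ub\theta,\ub\eta,\ub\alpha$ are obtained by exchanging $L$ and $\ub L$. We identify scalars with multiples of the identity, and a hat denotes a trace-free part. For $g_0$ we have $\Omega=1$, $X=\ub X=1$, $\eta=\ub\eta=0$ and $K=-1$. We define
\begin{equation}\label{defU}
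\Gamma=(\log\Omega,\ X-1,\ \ub X-1,\ \eta,\ \ub\eta),\qquad U=(\Gamma,\ \nabla\Gamma,\ K+1).
\end{equation}
The curvature of $g$ is measured in the frame formed by $L/\Omega$, $\ub L/\Omega$ and a $g$-orthonormal frame of $\Sigma_{s,z}$.

For tensors tangent to the surfaces, let $\mathcal L_\pm$ be the Lie derivatives along $sL$ and $s\ub L$. Then $\mathcal L_+\gamma=2\gamma(X-1)$ and $\mathcal L_-\gamma=2\gamma(\ub X-1)$. Let $\nabla_\pm$ be the corresponding derivatives which preserve $\gamma$. For instance, $\nabla_+\Phi=\mathcal L_+\Phi-(X-1)\Phi$ for a one-form, and $\nabla_+\Phi=\mathcal L_+\Phi-[\Phi,X]$ for an endomorphism. Put
\[
\nabla_z=\frac{\nabla_+-\nabla_-}{2s},\qquad\cD=(\nabla,\nabla_z),\qquad\|\Phi(s)\|_{H^N}^2=\sum_{j\le N}\int_\T\int_{\Sigma_{s,z}}|\cD^j\Phi|_\gamma^2\,d\mu_\gamma dz,
\]
where $|\cD^j\Phi|^2$ is summed over all words of length $j$. A norm without subscript is an $L^2$ norm. Our basic control quantity is
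\[
m=m(s)=\ez+\sup_{s_0\le s'\le s}\|U(s')\|_{H^4}.
\]

By (D3), $g$ has an isometry which exchanges $u$ and $\ub u$. It commutes with the flow of $L+\ub L$, so it fixes $\{z=0\}$ and $\{z=\pi\}$ pointwise. It reverses $Z=\frac12(L-\ub L)$. The orbit of $Z$ through a point of $\{z=0\}$ therefore reaches the same point at the parameters $\pi$ and $-\pi$, and so it is closed. We label $\mathcal H\cap\{z=0\}$ by $y=(t,x)/s_0\in\mathbb H^2$. We transport $y$ along $L+\ub L$ inside $\{z=0\}$, and then along $Z$. In the coordinates $(s,z,y)$,
\begin{equation}\label{coord}
sL=\partial_++w,\qquad s\ub L=\partial_-+w,\qquad\partial_\pm:=\partial_\tau\pm s\partial_z,
\end{equation}
where $w$ is tangent to $\Sigma_{s,z}$ and vanishes at $z=0$. Conjugation is the substitution $z\mapsto-z$. Since $[\ub L,L]=2s^{-2}\Omega^2(\eta-\ub\eta)^\sharp$, we have
\begin{equation}\label{metric}
\partial_zw=-s^{-1}\Omega^2(\eta-\ub\eta)^\sharp,\qquad\partial_z\gamma=s^{-1}\gamma(X-\ub X),\qquad\partial_\tau\gamma=\gamma(X+\ub X-2)-\mathcal L_w\gamma .
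\end{equation}

\subsection{Structure equations}

The vacuum null structure equations (see \cite[Chapter 1]{Ch} or \cite{LR1}) take the following form in our normalization:
\begin{align}
\nabla_-X&=X-\tfrac12(\theta\ub X+\ub\theta X)+\Omega^2\big(2\sym\nabla\eta+2\eta\otimes\eta-K\big),\label{eX}\\
\mathcal L_+\eta&=\dv X-\nabla\theta+\theta\ub\eta,\label{eeta}\\
\nabla_+(\Omega^{-2}\theta)&=\Omega^{-2}(\theta-|X|^2),\label{eRay}\\
\nabla_+(\Omega^{-2}X)&=\Omega^{-2}(X-X^2-s^2\alpha),\label{ealpha}\\
\eta+\ub\eta&=2\nabla\log\Omega .\label{eOm}
\end{align}
The conjugate equations hold too. The Gauss and Codazzi equations have been used to remove the spacetime curvature from \eqref{eX} and \eqref{eeta}. The variation formula for the Gauss curvature gives
\begin{equation}\label{eK}
\nabla_+K=\dv(\dv X-\nabla\theta)-(\theta-2)K .
\end{equation}

We write $*$ for a contraction. We write $\cF$ for any tensor which is built from $U$ by contractions and smooth functions of its scalar components, vanishes at $U=0$, and has coefficients bounded in $s$. By the Gauss, Codazzi and Ricci equations of $\Sigma_{s,z}$,
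\begin{equation}\label{other}
\text{all curvature components of $g$ other than $\alpha,\ub\alpha$ have the form }s^{-2}\cF .
\end{equation}
The commutators satisfy
\begin{equation}\label{comm}
[\nabla_\pm,\nabla]\Phi,\quad[\nabla_z,\nabla]\Phi,\quad[\nabla_\pm,\nabla_z]\Phi\ =\ \cF*\nabla\Phi+\cF*\Phi,\qquad[\nabla,\nabla]\Phi=K*\Phi .
\end{equation}
The first two follow from the variation formula for the connection. For the third, $Zs=0$ reduces the computation to $s[s^{-1}\nabla_+,s^{-1}\nabla_-]$. This operator preserves $\gamma$. Hence it is the derivative along $s[L,\ub L]$ plus a skew term, formed from $\curl(s[L,\ub L])$ and $s^{-1}[X,\ub X]$.

\begin{lem}\label{lemloc}
For small $\ez$ the foliation exists near $\mathcal H$, and $\|U(s_0)\|_{H^N}\lesssim_N\ez$ for all $N$. Suppose that it exists on $[s_0,s_1)$, with $s_1<\infty$, $m$ small and $\|U\|_{H^{12}}$ bounded. Then $U$ is supported in a fixed compact set of labels, and the foliation extends beyond $s_1$.
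\end{lem}
\begin{proof}
The eikonal equation is noncharacteristic on $\mathcal H$. At points whose causal past meets $\mathcal H$ only in its flat part, we have $s=\sqrt{t^2-r^2}$ and $U=0$. Together with \eqref{cauchy} and finite speed of propagation, this gives the initial bounds and the support property.

The slice $\{s=\text{const}\}$ has metric $\Omega^2dz^2+s^2\gamma$, which is controlled by \eqref{metric}. Its second fundamental form is determined by $U$ and $\nabla_\pm\log\Omega$. The latter are controlled by $U$ and $s\nabla_zU$, through \eqref{eRay}, \eqref{eX} and $\nabla_+\theta=\nabla_-\theta+2s\nabla_z\theta$. So the slices with $s<s_1$ carry data with uniform $C^6$ bounds, which are flat outside a fixed compact set. Local existence for \eqref{EVE} and for the eikonal equation extends the foliation from each slice by a fixed amount. The slices are complete, so the result is a globally hyperbolic development and embeds in $M_\ez$.
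\end{proof}

\subsection{Sobolev and elliptic inequalities}

In this subsection $(\Sigma,\sigma)$ is a complete, simply connected surface with curvature $-2\le K_\sigma\le-1/2$. All tensors are smooth with compact support, and the constants do not depend on $\sigma$.

\begin{lem}\label{lemSob}
For $j\le N$ and $j_1+\dots+j_l\le N$ we have
\begin{gather*}
\|\Phi\|_{L^\infty}\lesssim\|\Phi\|_{H^2},\qquad\|\Phi\|_{H^j}\lesssim_N\|\Phi\|^{1-j/N}\|\Phi\|_{H^N}^{j/N},\\
\|\nabla^{j_1}\Phi_1*\dots*\nabla^{j_l}\Phi_l\|\lesssim_N\sum_i\|\Phi_i\|_{H^N}\prod_{i'\ne i}\|\Phi_{i'}\|_{L^\infty}.
\end{gather*}
The same holds on $(\Sigma\times\T,\sigma+dz^2)$. It also holds on the slices $\{s=\mathrm{const}\}$, with $\cD$ in place of $\nabla$, when $|U|$ is small.
\end{lem}
\begin{proof}
Unit balls of $\Sigma$ are uniformly bi-Lipschitz to Euclidean balls. By \eqref{metric}, the metric $\gamma+dz^2$ of a slice is uniformly equivalent to a product. The first inequality thus follows from the scalar embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$, and Kato's inequality. The others follow from Hamilton's interpolation inequalities \cite[Section 12]{Ha}, whose proofs use only integration by parts and H\"older's inequality. Integrating $\nabla_z$ by parts adds only the bounded factor $(\theta-\ub\theta)/2s$.
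\end{proof}

\begin{lem}\label{lemell}
For functions $f$ on $\Sigma$ we have
\begin{gather}
\|f\|\lesssim\|\nabla f\|,\qquad\|f\|_{L^\infty}^2\lesssim\|f\|\,\|\nabla f\|_{L^\infty},\label{gap}\\
\|f\|_{H^{j+2}}\lesssim_j\|\Delta f\|_{H^j}+\|K_\sigma+1\|_{H^j}\|\nabla f\|_{L^\infty}.\label{ell}
\end{gather}
If $M\ge\|\Delta f\|+\|\Delta f\|_{L^\infty}$, then
\begin{equation}\label{log}
\|\nabla f\|_{L^\infty}+\|\nabla^2f\|_{L^\infty}\lesssim M\log\big(2+\|\Delta f\|_{H^3}/M\big).
\end{equation}
\end{lem}
\begin{proof}
The first bound in \eqref{gap} is McKean's inequality \cite{McK}. It implies $\|f\|_{H^1}\lesssim\|\Delta f\|$. The second holds because balls of radius $\rho$ have area at least $\pi\rho^2$.

Integration by parts gives $\|\nabla^2\Phi\|\lesssim\|\Delta\Phi\|+\|\Phi\|_{H^1}$ for any tensor. Also
\begin{equation}\label{commLap}
[\Delta,\nabla^j]f=\sum_{i+l=j-1}\nabla^iK_\sigma*\nabla^{l+1}f .
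\end{equation}
Now \eqref{ell} follows by induction from Lemma \ref{lemSob}.

By uniformization and the Ahlfors-Yau Schwarz lemma \cite{Yau}, $\sigma=e^{2\phi}\sigma_{\mathbb H^2}$ with $|\phi|\lesssim1$. The equation $\Delta_{\mathbb H^2}\phi=-1-K_\sigma e^{2\phi}$ then gives $|\nabla\phi|\lesssim1$. Center the Poincar\'e disc at a given point. On the Euclidean disc of radius $1/2$, the Euclidean Laplacian of $f$ is $O(M)$ and has Lipschitz norm $O(M+\|\Delta f\|_{H^3})$, while $\|f\|\lesssim M$. So \eqref{log} follows from the classical logarithmic bound for the second derivatives of a Newtonian potential.
\end{proof}

\subsection{Admissible data}

The construction below follows the gluing method of Corvino \cite{Co}, with solution operators as in \cite{MOT}.

\begin{prop}\label{propdata}
Let $\mathfrak g^{(1)}$ be a smooth symmetric tensor, supported in $\{r<r_0\}$ and invariant under $x\mapsto-x$ and $z\mapsto-z$. Suppose that it solves the linearized constraint $\partial_i\partial_j(\mathfrak g^{(1)}_{ij}-\delta_{ij}\tr\mathfrak g^{(1)})=0$. Then there is an admissible family with first order term $(\mathfrak g^{(1)},0)$.
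\end{prop}
\begin{proof}
Let $\mathfrak D=\{r\le r_0\}\times\T$. On a star-shaped domain, Bogovskii's operator is a right inverse of the divergence on functions of mean zero. It keeps supports inside the domain and is pseudodifferential of order $-1$ \cite{CM}. A partition of unity gives such an operator on $\mathfrak D$.

Apply it to an invariant function $f$ of mean zero, and average over the two symmetries. The components of the resulting vector field have mean zero by parity, so we may apply the operator again. After symmetrizing and averaging we get an invariant symmetric tensor $\pi$ with $\partial_i\partial_j\pi_{ij}=f$. Then $\mathcal Sf=\pi-\frac12(\tr\pi)\delta$ is a right inverse of the linearized scalar curvature. It has order $-2$ and is supported in $\mathfrak D$.

Let $\mathfrak c_a=dr^2+(1+a\chi(r))^2r^2d\omega^2+dz^2$, where $\chi=0$ near $0$ and $\chi=1$ for $r\ge r_0/2$. By Gauss-Bonnet, $\partial_a\int\mathrm{Scal}(\mathfrak c_a)\,dxdz=-8\pi^2$ at $a=0$. The implicit function theorem therefore solves
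\[
\mathrm{Scal}(\mathfrak c_a+\ez\mathfrak g^{(1)}+\mathcal Sf)=0
\]
with $(a,f)=O(\ez^2)$ in $\R\times H^2$, where $f$ is invariant, supported in $\mathfrak D$ and of mean zero. Commutators of $\mathcal S$ with derivatives again have order $-2$. Taking difference quotients repeatedly shows that $f$ is smooth and is $O(\ez^2)$ in every $H^j$. We take $\mathfrak k_\ez=0$.
\end{proof}

For example, let $\phi\in C_c^\infty(\{|x|<r_0\})$ be even and nonzero, and put $\mathfrak g^{(1)}=\cos z\,\sym(\nabla_x\nabla_x^\perp\phi)$. Then $R^{(1)}_{azbz}=\frac12\mathfrak g^{(1)}_{ab}$ on the initial slice, so $\partial_zR^{(1)}\not\equiv0$.

\section{Main lemmas}\label{sE}

\subsection{Top order energy estimate}

\begin{lem}\label{lemtop}
There is an absolute constant $C_0$ with the following property. For every $N$, as long as $m$ is below a threshold depending on $N$,
\begin{equation}\label{top}
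\|U(s)\|_{H^N}\lesssim_N\ez s^{C_0}.
\end{equation}
Consequently, for all $j$ and $\delta>0$, as long as $m$ is below a threshold depending on $j$ and $\delta$,
\begin{equation}\label{slowgrowth}
\|U(s)\|_{H^j}\lesssim_{j,\delta}ms^\delta .
\end{equation}
\end{lem}
\begin{proof}
Set
\[
\beta=\dv X-\nabla\theta,\qquad\varsigma=\curl\eta,\qquad\mu=K+1-\dv\eta,\qquad\varphi=\log(\Omega^{-2}\theta/2).
\]
Equations \eqref{eX}--\eqref{eRay}, \eqref{eK} and \eqref{comm} give the transport equations
\begin{equation}\label{transp}
\nabla_-X=\cF,\qquad\nabla_+(\eta,\ \varphi,\ \nabla\varphi,\ \mu)=\cF .
\end{equation}
In the equation for $\mu$, the two terms $\dv\beta$ cancel.

Let $\varepsilon_{AB}$ be the area form, so that $\varsigma=\varepsilon^{BA}\nabla_B\eta_A$. For $\Phi=2\sym\nabla\eta-K$ one has
\[
(\dv\Phi-\nabla\tr\Phi)_A=\nabla_AK+\varepsilon_{BA}\nabla^B\varsigma+2K\eta_A .
\]
Hence
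\begin{equation}\label{pair}
\nabla_-\beta_A=\Omega^2(\nabla_AK+\varepsilon_{BA}\nabla^B\varsigma)+\cF,\qquad\nabla_+K=\dv\beta+\cF,\qquad\nabla_+\varsigma=\curl\beta+\cF .
\end{equation}

In this proof $C$ is independent of $j$. Let $\mathr{}$\hspace{0pt}$\mathrm{Err}_j$ denote any quantity bounded by $C_j\|U\|_{H^{j-1}}+C_jm\|U\|_{H^j}$, where the first term is absent for $j=0$. Apply $\cD^j$ to \eqref{transp} and \eqref{pair}. We use \eqref{comm}, Lemma \ref{lemSob} and $|U|+|\cD U|\lesssim m$. The differentiated unknowns then solve the same equations, with each $\cF$ replaced by a term of $L^2$ norm at most $C\|\cD^jU\|+\mathrm{Err}_j$. Here the first term comes from the linear part of $\cF$, which acts only on the original indices.

Let $V=(X-1,\eta,\varphi,\nabla\varphi,\mu)$ and define
\[
e_j^2=\iint\Big(|\cD^jV|^2+\frac1\theta|\cD^j\beta|^2+\frac{\Omega^2}\theta\big(|\cD^j(K+1)|^2+|\cD^j\varsigma|^2\big)+\text{conjugate terms}\Big)d\mu_\gamma dz .
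\]
Periodicity in $z$ gives $\frac d{d\tau}\iint f=\iint(\nabla_\pm f+\cF f)$, with either sign. We use for each term the sign which appears in its equation. The weights are chosen so that $\nabla_-(1/\theta)=\cF$ and $\nabla_+(\Omega^2/\theta)=\cF$, by \eqref{eX} and \eqref{eRay}. The principal terms of \eqref{pair} add up to $2\Omega^2/\theta$ times a divergence. Therefore
\begin{equation}\label{ej}
\tfrac d{d\tau}e_j^2\le Ce_j\big(e_j+\|\cD^jU\|+\mathrm{Err}_j\big).
\end{equation}

We recover $U$ from \eqref{eOm} and the identities
\begin{gather*}
2\log\Omega=\log(\theta/2)-\varphi,\qquad\nabla\theta=\theta(\nabla\varphi+\eta+\ub\eta),\\
\dv\hat X=\beta+\tfrac12\nabla\theta,\qquad\dv\eta=K+1-\mu,\qquad\curl\eta=\varsigma .
\end{gather*}
Integration by parts gives $\|\nabla\Phi\|^2\le2\|\dv\Phi\|^2+C'\|\Phi\|^2$ for symmetric trace-free tensors. For one-forms it gives $\|\nabla\Phi\|^2\le\|\dv\Phi\|^2+\|\curl\Phi\|^2+C'\|\Phi\|^2$. Additional free indices are allowed, and only $C'$ depends on their number. We apply these bounds to each word in $\cD^j\hat X$ and $\cD^j\eta$. For the word $\nabla_z^j$ the constant $C'$ is absolute. Every other word contains $\nabla$, so its norm is $\mathrm{Err}_j$, because $\nabla\Gamma$ is part of $U$. Thus
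\begin{equation}\label{recover}
\|\cD^jU\|\le Ce_j+\mathrm{Err}_j .
\end{equation}

Put $e^2=\sum_{j\le N}\delta_N^{2j}e_j^2$. Choose first $\delta_N$ and then $m$ small. Then \eqref{recover} gives $\sum_{j\le N}\delta_N^{2j}(\|\cD^jU\|^2+\mathrm{Err}_j^2)\le Ce^2$, and \eqref{ej} gives $\frac d{d\tau}e^2\le2C_0e^2$. This proves \eqref{top}. Interpolating with $\|U\|\le m$, for $N>\max(j,C_0j/\delta)$, proves \eqref{slowgrowth}.
\end{proof}

\subsection{Nonlinear transforms}

We now regard tangent tensors as tensors on the $y$-surface $\Sigma$ which depend on $(\tau,z)$. Let $\av\cdot$ be the mean in $z$. Let $\gamma_0$ be the value of $\gamma$ at $(s_0,0)$. It has bounded geometry, uniformly in $\ez$. We measure tensors and their $(y,z)$-derivatives with $\gamma_0+dz^2$, and use three classes:
\begin{itemize}
\item $f=\cO(1)$ if $\|f\|_{C^j}\lesssim_{j,\delta}s^\delta$ for all $j$ and $\delta>0$;
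\item $f=\cO(m)$ if $f$ has compact support and $\|f\|_{H^j}\lesssim_{j,\delta}ms^\delta$ for all $j$ and $\delta>0$;
\item $\cN=s^{-1}\cO(m)$.
\end{itemize}
As in \eqref{slowgrowth}, each bound is required only while $m$ is below a threshold depending on $(j,\delta)$. In the end only finitely many of these bounds are used, so one threshold will suffice.

Integrate \eqref{metric} first in $\tau$ on $\{z=0\}$ and then in $z$. This gives $s^{-Cm}\gamma_0\lesssim\gamma\lesssim s^{Cm}\gamma_0$. The $\tau$-derivative on $\{z=0\}$ and the $z$-derivative of the connection of $\gamma$ are linear in $\nabla X$ and $\nabla\ub X$. So \eqref{slowgrowth} and induction on the number of derivatives give
\[
\gamma^{\pm1}=\cO(1),\qquad U=\cO(m),\qquad w\in\cN .
\]
In particular $\mathcal L_\pm f=\partial_\pm f+\cN$ whenever $f=\cO(1)$.

We say that $f=\cO(1)$ has \emph{type} $\pm$ if $\partial_zf$ and $\partial_\pm f$ are $\cO(m)$. We call $f$ \emph{slow} if it has both types. Types are preserved by products and by $(y,z)$-derivatives. The mean of a field of either type is slow. If $f$ is slow, then $\partial_zf=(\partial_+f-\partial_-f)/2s\in\cN$, and so $f-\av f\in\cN$. The metric $\gamma$ is slow, and hence so are its connection and its curvature.

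We write $f\equiv f'$ if $f-f'\in\partial_-\cN+\cN$. This relation is preserved by $(y,z)$-derivatives, by taking the mean, and by multiplication by fields of type $-$.

\begin{lem}\label{lemav}
If $f_+$ has type $+$ and $f_-$ has type $-$, then $f_-f_+\equiv f_-\av{f_+}$.
\end{lem}
\begin{proof}
Let $\Phi$ be the $z$-primitive of $f_+-\av{f_+}$ with mean zero. Then $\Phi$ and $\partial_+\Phi$ are $\cO(m)$, and $2s(f_+-\av{f_+})=\partial_+\Phi-\partial_-\Phi$. Hence $f_-(f_+-\av{f_+})=-\partial_-(f_-\Phi/2s)+\cN$.
\end{proof}

In the next statement, and from Subsection \ref{slow} on, $\nabla$, $\Delta$ and the norms refer to the metric $\sigma$ introduced there; only the norm of $U$ keeps its meaning. A dot denotes $\partial_\tau$, and $D$ is the $\tau$-derivative which preserves $\sigma$.

\begin{lem}\label{lemNL}
There is $\nu_0>0$ such that the following holds as long as $m\le\nu_0$. There are a complete metric $\sigma$, a $\sigma$-symmetric endomorphism $\lambda$ and functions $\psi,p$, all independent of $z$, together with a function $b$ and an endomorphism $S$ which depend on $z$. Put
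\[
\ub b(z)=b(-z),\qquad h=\tr\lambda+2p,\qquad\varrho=\av{|S|^2/b},\qquad G=(\lambda,\varrho,p,\nabla p,\nabla\psi,\nabla^2\psi).
\]
The fields $G,\psi,b-1,S$ have compact support. They are $O(m)$ in $L^2\cap L^\infty$ and $O(ms^{1/3})$ in $H^{10}$. Let $\cP_i$ denote any polynomial in $G$ whose monomials have degree at least $i$. Then the identities below hold up to errors whose $H^{10}$ norm is $O(\err)$, where $\err:=ms^{-1/3}$.

The geometry is recovered from
\begin{equation}\label{recon}
\begin{gathered}
\gamma=e^{2\psi}\sigma,\qquad\Omega^2=e^{2\psi}b\ub b,\qquad X=b(1+p+\lambda)+S,\qquad\av S=0,\\
\eta=\nabla\psi+\nabla\log\ub b,\qquad s\alpha=-2b\,\partial_z(S/b).
\end{gathered}
\end{equation}
The oscillating fields satisfy
\begin{equation}\label{rS}
\partial_-b=0,\qquad(D-s\partial_z)S=-\tfrac12hS .
\end{equation}
The remaining fields satisfy
\begin{gather}
\dot\sigma=2\sigma\lambda,\qquad\dot\varrho=-h\varrho,\qquad\dot\psi=p,\qquad\dot p+p=\Delta\psi+\tfrac12\varrho+2|\nabla\psi|^2-hp,\label{rpsi}\\
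D\lambda+\lambda=2\nabla^2\psi+(2p-2\Delta\psi-\varrho)+\cP_2,\label{rlam}\\
\dot h+h+\tfrac12h^2+|\hat\lambda|^2=2(2+h)p-\varrho,\label{rh}\\
\dv\lambda-\nabla\tr\lambda=\cP_1,\qquad K_\sigma+1=\cP_1 .\label{rcon}
\end{gather}
\end{lem}
\begin{proof}
\emph{Step 1: the oscillations of the foliation.} By \eqref{eX}--\eqref{eRay}, $X$ has type $-$, while $\eta$ and $\Omega^{-2}\theta$ have type $+$. Their conjugates have the opposite types. Define
\[
k=\av X=\av{\ub X},\qquad\theta_0=\tr k,\qquad b=\theta/\theta_0,\qquad S=X-bk,\qquad\varrho=\av{\tr(S^2)/b}.
\]
Then $k$ and $\varrho$ are slow, $b$ and $S$ have type $-$, and $\av b=1$, $\av S=0$.

The function $\Omega^{-2}\theta\ub\theta$ is a product of two fields of type $+$, and also of two fields of type $-$. So it is slow, and so is $\psi'=\frac12\log(\Omega^2/(b\ub b))$. Let $\psi=\av{\psi'}$. By \eqref{eOm},
\[
\eta-\nabla\log\ub b-\nabla\psi'=-(\ub\eta-\nabla\log b-\nabla\psi').
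\]
The left side has type $+$ and the right side has type $-$, so this one-form is slow. It is also odd in $z$. Therefore
\begin{equation}\label{etab}
\eta=\nabla\psi+\nabla\log\ub b+\cN .
\end{equation}

We have $\Omega^{-2}X=e^{-2\psi'}\ub b^{-1}(k+S/b)$. Here everything has type $+$ except $S/b$, for which $\partial_+(S/b)=2s\partial_z(S/b)+\cO(m)$. So \eqref{ealpha} gives $s\alpha=-2b\partial_z(S/b)+\cN$.

\emph{Step 2: averaging.} In this step and the next, $\nabla$, $\Delta$ and $K$ refer to $\bar\gamma=\av\gamma=\gamma+\cN$. Put
\[
\kappa=k-1,\qquad B=\nabla^2\psi+\nabla\psi\otimes\nabla\psi,\qquad F=e^{2\psi}(2B-K).
\]
By \eqref{metric}, $\partial_\tau\bar\gamma=2\bar\gamma\kappa+\cN$. By \eqref{etab},
\[
\ub b\,(\sym\nabla\eta+\eta\otimes\eta)=\ub bB+\nabla^2\ub b+2\sym(\nabla\ub b\otimes\nabla\psi)+\cN .
\]
The explicit terms on the right have type $+$, and the mean of their sum is $B$. Also $\partial_-X=\nabla_-X+[X,\ub X]+\cN$. Applying Lemma \ref{lemav} to \eqref{eX}, we obtain
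\begin{equation}\label{avX}
\partial_-X\equiv X-\tfrac12(\theta k+\theta_0X)+[X,k]+bF .
\end{equation}
The mean of \eqref{avX} is
\begin{equation}\label{avk}
\dot k\equiv(1-\theta_0)k+F .
\end{equation}
The trace of \eqref{avX} is $\partial_-(b\theta_0)\equiv b(\theta_0-\theta_0^2+\tr F)\equiv b\dot\theta_0$. Using this, and then subtracting $b$ times \eqref{avk} from \eqref{avX}, we find
\begin{equation}\label{avS}
\partial_-b\equiv0,\qquad\partial_-S\equiv(1-\tfrac12\theta_0)S+[S,k].
\end{equation}

The conjugate of \eqref{eRay} reads $\partial_-(\log\theta_0-2\psi'-\log b)=1-|\ub X|^2/\ub\theta+\cN$. The function $|\ub X|^2/\ub\theta$ has type $+$ and mean $(\tr k^2+\varrho)/\theta_0$. Hence
\begin{equation}\label{avRay}
\dot\theta_0-2\theta_0\dot\psi\equiv\theta_0-|k|^2-\varrho .
\end{equation}
Define the slow function $p$ by
\begin{equation}\label{defp}
2\theta_0p=|k|^2-\theta_0^2+\varrho+\tr F .
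\end{equation}
Then \eqref{avRay} and the trace of \eqref{avk} give $\dot\psi\equiv p$.

In the conjugate of \eqref{eeta} we have $\ub\theta\eta=\theta_0(\ub b\nabla\psi+\nabla\ub b)+\cN$. Averaging that equation in the same way gives
\[
\Phi:=\dv k-\nabla\theta_0+\theta_0\nabla\psi-\nabla p\equiv0 .
\]
The field $\Phi$ is independent of $z$, so $\Phi\in\partial_\tau\cN+\cN$. Also $\Phi$ and $\dot\Phi$ are $\cO(m)$. For large $s$, compare $\Phi(\tau)$ with its average over $[\tau-s^{-1/2},\tau]$. This yields
\begin{equation}\label{avCod}
J:=\dv k-\nabla\theta_0=\nabla p-\theta_0\nabla\psi+s^{-1/2}\cO(m).
\end{equation}

\emph{Step 3: the equation for $p$.} Each of the relations for $\dot k$, $\dot\psi$, $\partial_-b$ and $\partial_-S$ has an error $\partial_-N_1+N_2$ with $N_1,N_2\in\cN$. The term $N_1$ is given explicitly by Lemma \ref{lemav}, and for $k$ and $\psi$ it may be taken independent of $z$. We subtract $N_1$ from the corresponding unknown and keep the same names. We then replace $k$ by its $\bar\gamma$-symmetric part, which changes both $k$ and $\dot k$ by terms in $\cN$. Finally we recompute $\theta_0$, $F$, $\varrho=\av{|S|^2/b}$ and $p$ from the new unknowns. All relations of Step 2 now hold as equalities up to $s^{-1/2}\cO(m)$. We omit such errors below.

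Equation \eqref{avS} gives $\dot\varrho=(2-\theta_0)\varrho$. The variation formulas for the curvature and the Laplacian give
\begin{gather*}
\dot K=\dv J-K\tr\kappa,\\
\partial_\tau\tr B=\Delta p-2\kappa\cdot B-(2J+\nabla\theta_0-2\nabla p)\cdot\nabla\psi .
\end{gather*}
Insert \eqref{avCod}, and put $P=e^{2\psi}(\Delta\psi+2|\nabla\psi|^2)$. The terms $\Delta p$ and $\nabla\theta_0\cdot\nabla\psi$ cancel, and we get
\[
\partial_\tau\tr F=2p\tr F-2\kappa\cdot F+2\theta_0P .
\]
From \eqref{avk},
\[
\partial_\tau(|k|^2-\theta_0^2)=2(1-\theta_0)(|k|^2-\theta_0^2)+2k\cdot F-2\theta_0\tr F .
\]
Differentiating \eqref{defp} therefore gives
\[
\partial_\tau(2\theta_0p)=4\theta_0(1-\theta_0)p+2p\tr F+\theta_0\varrho+2\theta_0P .
\]
Since $\dot\theta_0=\theta_0(1-\theta_0)+\tr F$, we conclude that
\begin{equation}\label{avp}
\dot p+(\theta_0-1)p=P+\tfrac12\varrho .
\end{equation}

\emph{Step 4: a conformal change.} Set $\sigma=e^{-2\psi}\bar\gamma$ and $\lambda=\kappa-p$. Then $h=\theta_0-2$ and $\Delta_\sigma=e^{2\psi}\Delta_{\bar\gamma}$. Step 1 gives \eqref{recon}. Equations \eqref{avS}, \eqref{avp} and \eqref{avRay} give \eqref{rS}, \eqref{rpsi} and \eqref{rh}.

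With derivatives now taken for $\sigma$, the trace-free part of $F$ is that of $2\nabla^2\psi$, up to $\cP_2$. Its trace is given by \eqref{defp}. So \eqref{avk} becomes
\[
D\kappa+\kappa=2\nabla^2\psi+(2p-\Delta\psi-\tfrac12\varrho)+\cP_2 .
\]
Subtracting the equation for $p$ gives \eqref{rlam}. The first part of \eqref{rcon} is \eqref{avCod}. The second follows from \eqref{defp}, which reads
\[
K_\sigma=2\Delta\psi+|\nabla\psi|^2-\theta_0p-\det k+\tfrac12\varrho .
\]

Up to $\cN$, the fields $G,\psi,b-1,S$ are obtained from $U,\cD U,\cD^2U$ by means and pointwise operations. So they are $O(m)$ in $L^2\cap L^\infty$. They are also $\cO(m)$. Outside a compact set $\sigma=\gamma_0$, so $\sigma$ is complete. Since $\sigma^{\pm1}=\cO(1)$, passing to the norms of $\sigma$ costs only a factor $s^\delta$.
\end{proof}

\subsection{Lower order energy estimates}\label{slow}

Let $m\le\nu_0$, where we decrease $\nu_0$ if necessary. By \eqref{rcon}, Lemmas \ref{lemSob} and \ref{lemell} apply to $\sigma$. Put
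\[
G_6=\|G\|_{H^6},\quad G_\infty=\|G\|_{L^\infty},\quad W=\|(b-1,S)\|_{H^6(\Sigma\times\T)},\quad W_\infty=\|(b-1,S)\|_{L^\infty}.
\]

\begin{lem}\label{lemlow}
There are a constant $c>0$ and functions $0\le E\le\mathcal E\lesssim G_6$ of $\tau$ such that
\begin{align}
\dot E+cE&\lesssim G_\infty G_6+\err,&\|p\|_{H^7}+\|\Delta\psi+\tfrac12\varrho\|_{H^6}&\lesssim E+G_\infty G_6+\err,\label{E1}\\
\dot{\mathcal E}+c\,\mathcal E&\lesssim W_\infty W+\err,&G_6&\lesssim\mathcal E+W_\infty W+\err,\label{E2}\\
\dot W&\lesssim G_\infty W+W_\infty G_6+\err,&\Big|\frac d{d\tau}\int_\Sigma\varrho\,e^{2\psi}d\mu_\sigma\Big|&\lesssim m\err .\label{E3}
\end{align}
If $W+G_6\le1$, then also
\begin{equation}\label{E4}
\|U\|_{H^4}\lesssim W+G_6+\err .
\end{equation}
\end{lem}
\begin{proof}
We omit the errors of Lemma \ref{lemNL} from the identities. They contribute $O(\err)$, and they are never differentiated in $\tau$. For a tensor $\Phi$ and a one-form $Y$ we have
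\begin{equation}\label{commD}
\begin{gathered}
{[D,\nabla^j]}\Phi=\sum_{i+l=j}\nabla^i\lambda*\nabla^l\Phi,\\
D\dv Y=\dv DY-\lambda\cdot\nabla Y-(\dv\lambda-\nabla\tr\lambda)\cdot Y .
\end{gathered}
\end{equation}

Define
\[
q_0=\Delta\psi+\tfrac12\varrho+2|\nabla\psi|^2-hp,\qquad Y=\nabla p-\lambda\nabla\psi,\qquad q_1=\dv Y .
\]
By Lemma \ref{lemNL} we have $D\nabla\psi=Y$, $\dot p=q_0-p$, $D\lambda=\cP_1$ and $\dot\varrho=\cP_2$. Hence $DY=\nabla q_0-Y+\cP_2$. Using \eqref{commD} and \eqref{rcon} we obtain the damped wave system
\begin{equation}\label{qsys}
\dot q_0=q_1+\cP_2,\qquad\dot q_1+q_1=\Delta q_0+\cP_1*\nabla\cP_1+\cP_2 .
\end{equation}
By Lemma \ref{lemSob}, its nonlinear terms are $O(G_\infty G_6)$ in $H^6\times H^5$.

For $0\le j\le5$ let
\[
E_j^2=\|\nabla^j(q_1+\tfrac12q_0)\|^2+\tfrac14\|\nabla^jq_0\|^2+\|\nabla^{j+1}q_0\|^2 .
\]
We have $q_0=\cP_1$ and $q_1=\dv\cP_1$. So the commutators \eqref{commD} and \eqref{commLap} are also $O(G_\infty G_6+\err)$, except for the part of \eqref{commLap} which comes from the constant curvature $-1$. This gives
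\[
\tfrac d{d\tau}E_j^2+\|\nabla^jq_1\|^2+\|\nabla^{j+1}q_0\|^2\lesssim E_j\Big(\sum_{i<j}E_i+G_\infty G_6+\err\Big).
\]
For $j=0$, the two dissipative terms control $E_0^2$, by \eqref{gap}. For $j\ge1$, they control $E_j^2$ up to $CE_{j-1}^2$. So $E^2=\sum_j\delta^jE_j^2$, with a small fixed $\delta$, satisfies the first part of \eqref{E1}.

Apply \eqref{ell} to $\Delta\psi=q_0-\frac12\varrho+\cP_2$ and $\Delta p=q_1+\dv(\lambda\nabla\psi)$. This gives the second part of \eqref{E1} and
\[
\|\psi\|_{H^8}\lesssim E+\|\varrho\|_{H^6}+G_\infty G_6+\err,\qquad\text{where }\|\varrho\|_{H^6}\lesssim W_\infty W .
\]
Since $G_\infty$ is small, it follows that $G_6\lesssim E+\|\lambda\|_{H^6}+W_\infty W+\err$. By \eqref{rlam},
\[
\tfrac d{d\tau}\|\lambda\|_{H^6}+\|\lambda\|_{H^6}\lesssim E+W_\infty W+G_\infty G_6+\err .
\]
Thus $\mathcal E=E+\delta'\|\lambda\|_{H^6}$ satisfies \eqref{E2}, if first $\delta'$ and then $\nu_0$ are small.

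The bound for $\dot W$ follows from \eqref{rS} and \eqref{commD}, because $s\partial_z$ is skew and commutes with $\nabla$. The measure $e^{2\psi}d\mu_\sigma$ has logarithmic derivative $h$. So the second part of \eqref{E3} follows from \eqref{rS} and $\|S\|\lesssim m$. Finally, \eqref{E4} follows from \eqref{recon}, \eqref{rcon} and Lemma \ref{lemSob}. Here we use that the connections of $\gamma$ and $\sigma$ differ by terms in $\nabla\psi$, up to $\cN$, and that $\nabla_z-\partial_z\in\cN$.
\end{proof}

\section{Proof of the almost global existence}\label{sM}

\subsection{Bootstrap assumption}

For a large constant $\Lambda$ to be chosen, we assume that the foliation exists on an interval $[\tau_0,\tau_*]$ and that
\begin{equation}\label{boot}
m+W\le\Lambda\ez\qquad\text{on }[\tau_0,\tau_*].
\end{equation}
Implied constants will not depend on $\Lambda$, while $\ez$ is taken small depending on $\Lambda$.

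\begin{prop}\label{propboot}
Let $0<T<T_*$. If $\Lambda$ is large enough, $\ez$ is small and $\tau_*\le T/\ez^2$, then \eqref{boot} implies $m+W\le\frac12\Lambda\ez$ on $[\tau_0,\tau_*]$.
\end{prop}

By Lemmas \ref{lemloc} and \ref{lemtop} and continuity, this gives existence and \eqref{boot} up to $\tau=T/\ez^2$. We divide the proof at
\[
\tau_1=\ez^{-1/2}.
\]
The argument for $\tau\le\tau_1$ does not involve $T_*$, and it also establishes \eqref{rad}.

\subsection{Improved estimates in the linear regime}

Let $\tau\le\min(\tau_*,\tau_1)$. Since $G_\infty+W_\infty\lesssim\Lambda\ez$, Lemma \ref{lemlow} gives
\[
\tfrac d{d\tau}(W+\mathcal E)\lesssim\Lambda\ez(W+\mathcal E)+me^{-\tau/3}.
\]
Let $\tau'$ be a large constant. By \eqref{top}, $m+W+G_6\lesssim_{\tau'}\ez$ on $[\tau_0,\tau']$. The quantity $\Lambda\ez\tau_1$ is small. So for $\tau\ge\tau'$, Gronwall's inequality, \eqref{E2} and \eqref{E4} give
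\[
\|U\|_{H^4}+W+G_6\le C_{\tau'}\ez+Ce^{-\tau'/3}m .
\]
Fix $\tau'$ with $Ce^{-\tau'/3}\le1/2$. Then
\begin{equation}\label{lin1}
m+W+G_6\lesssim\ez .
\end{equation}
This improves \eqref{boot} for large $\Lambda$. So the solution reaches $\tau_1$, and \eqref{lin1} holds on $[\tau_0,\tau_1]$. Now \eqref{E2} and \eqref{E1} give $G_6\lesssim\ez e^{-c'\tau}+\ez^2$ and $E\lesssim\ez e^{-c'\tau}+\ez^4$ for some $c'>0$. In particular
\begin{equation}\label{lin2}
G_6(\tau_1)\lesssim\ez^2,\qquad E(\tau_1)\lesssim\ez^4 .
\end{equation}

We next identify $S$ with the radiation field. On $[\tau_0,\tau_1]$, the metrics $\sigma$ and $\gamma_0$ agree with the hyperbolic metric up to a factor $1+O(\ez^{1/2})$. By \eqref{recon}, \eqref{rS} and \eqref{lin1},
\begin{equation}\label{lin3}
|s\alpha+2\partial_zS|+|\partial_-\partial_zS|\lesssim\ez^2+\ez s^{-1/3}.
\end{equation}
The integral curves of $\partial_-$ are the curves on which $\xi=s+z$ and $y$ are constant. So $Q_\ez(s,\xi,y):=\ez^{-1}s\alpha(s,\xi-s,y)$ is bounded, and
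\begin{equation}\label{lin4}
|Q_\ez(s,\xi,y)-Q_\ez(s',\xi,y)|\lesssim (s')^{-1/3}+\ez^{1/2},\qquad s_0\le s'\le s\le e^{\tau_1}.
\end{equation}

For fixed $s$, \eqref{cauchy} shows that $Q_\ez$ converges uniformly as $\ez\to0$ to $Q_0=s\alpha^{(1)}(sy,\xi-s)$. By \eqref{lin4}, $Q_0$ has a uniform limit as $s\to\infty$. By \eqref{lin3}, this limit has mean zero in $\xi$. This proves \eqref{rad}. Letting first $\ez\to0$ and then $s'\to\infty$ in \eqref{lin4}, and using $\av S=O(\err)$, we obtain
\begin{equation}\label{lin5}
\partial_z^iS=\ez\big(\partial_\xi^iA(s+z,y)+o(1)\big)\quad(i=0,1),\qquad\varrho=\ez^2(\varrho_0+o(1)),
\end{equation}
uniformly for $\ez^{-1}\le s\le e^{\tau_1}$.

We can now decide when $T_*$ is finite. If $\partial_zR^{(1)}\equiv0$, then \eqref{rad} forces $A=0$. Conversely, suppose that $A=0$. By \eqref{rad}, its mirror image and the linearization of \eqref{other}, we have $sR^{(1)}(sy,z)\to0$ for each $y$, uniformly in $z$. Let $f$ be the $n$-th Fourier coefficient of a Cartesian component of $R^{(1)}$, with $n\ne0$. It solves the Klein-Gordon equation of mass $|n|$ with smooth, compactly supported data. By stationary phase,
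\[
sf(sy)=c_+(y)e^{i|n|s}+c_-(y)e^{-i|n|s}+o(1).
\]
Here $c_\pm(y)$ are nonzero multiples of the Fourier transforms of the two half-wave parts of the data, at the frequencies with velocity $y$. So $c_\pm\equiv0$ and $f\equiv0$. Hence $T_*<\infty$ exactly when $\partial_zR^{(1)}\not\equiv0$.

\subsection{Improved estimates in the nonlinear regime}

Let $\tau\ge\tau_1$. The estimates in this paragraph use only $m\le\nu_0$, and they will be needed again in Section \ref{sU}. Set
\[
\cJ(\tau,y)=\exp\int_{\tau_1}^\tau h(\tau',y)\,d\tau' .
\]
We have $\cJ^{\pm1}\le e^{C\nu_0\tau}$ and $\err\le e^{-\tau/3}$, and $\int_{\tau_1}^\infty e^{-\tau/4}d\tau\lesssim\ez^{10}$. Integrating \eqref{rS} and \eqref{rpsi}, we see that
\begin{equation}\label{cons}
b,\quad\cJ^{1/2}|S|,\quad\cJ^{1/2}|\partial_zS|,\quad\cJ\varrho\qquad\text{are constant along $\partial_-$ up to }O(\ez^{10}).
\end{equation}
By \eqref{E3} and \eqref{lin1} we also have $\|\varrho\|_{L^1}\lesssim\ez^2$. Hence
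\begin{equation}\label{rhoL2}
\|\varrho\|\lesssim\ez\|\varrho\|_{L^\infty}^{1/2}.
\end{equation}

Now assume \eqref{boot}, with $\tau_1\le\tau\le\tau_*\le T/\ez^2$. From \eqref{lin2}, \eqref{E2} and \eqref{E1},
\begin{equation}\label{nl1}
G_6\lesssim\Lambda^2\ez^2,\qquad\|p\|_{H^7}+\|\Delta\psi+\tfrac12\varrho\|_{H^6}\lesssim\Lambda^4\ez^4 .
\end{equation}

Let $f=h+\varrho$. By \eqref{rh}, \eqref{rpsi} and \eqref{nl1}, $\dot f+f=O(\Lambda^4\ez^4)$. Since $f(\tau_1)=O(\ez^2)$, the integral $I=\int_{\tau_1}^\tau f$ satisfies $|I|\le\ez$ for small $\ez$. By \eqref{cons} and \eqref{lin5},
\[
\partial_\tau(\cJ e^{-I})=-\varrho\cJ e^{-I}=-\ez^2(\varrho_0+o(1)).
\]
Integrating gives
\begin{equation}\label{Jac}
\cJ=1-\ez^2\varrho_0(y)\tau+o(1)\ge\tfrac12(1-T/T_*).
\end{equation}
Inserting this in \eqref{cons} and \eqref{rhoL2}, we obtain bounds which do not depend on $\Lambda$:
\begin{equation}\label{nl2}
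W_\infty\lesssim_T\ez,\qquad\|\varrho\|+\|\varrho\|_{L^\infty}\lesssim_T\ez^2 .
\end{equation}

Let $W^*(\tau)=2+\ez^{-1}\sup_{[\tau_1,\tau]}W$. By \eqref{E2}, \eqref{lin2} and \eqref{nl2}, we have $G_6\lesssim_T\ez^2W^*$. By \eqref{nl1} and \eqref{nl2}, we may apply \eqref{log} to $\psi$ with $M=C_T\ez^2$. This gives
\[
|\nabla\psi|+|\nabla^2\psi|\lesssim_T\ez^2\log W^* .
\]
Integrating the damped equation \eqref{rlam} gives the same bound for $|\lambda|$. Hence $G_\infty\lesssim_T\ez^2\log W^*$. Now \eqref{E3} and \eqref{lin1} yield
\[
W^*(\tau)\le C+C_T\ez^2\int_{\tau_1}^\tau W^*\log W^*\,d\tau' .
\]
Since $\ez^2\tau\le T$, it follows that $W^*\lesssim_T1$. By \eqref{E4} we get $m+W\lesssim_T\ez$. Choosing $\Lambda$ large proves Proposition \ref{propboot}.

The bound $s|\mathrm{Riem}(g)|\lesssim_T\ez$ follows from \eqref{recon} and \eqref{other}. It remains to prove \eqref{profile}. In vacuum, $\mathcal K$ is $8$ times the difference of the squared norms of the electric and magnetic parts of the curvature. Up to the terms in \eqref{other}, these parts are $(\alpha+\ub\alpha)/4\Omega^2$ and the dual of $(\alpha-\ub\alpha)/4\Omega^2$. On $\{z=0\}$ we have $\alpha=\ub\alpha$. So, for $s\ge\ez^{-1}$,
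\[
s^2\mathcal K=2|s\alpha|^2+o(\ez^2)=8|\partial_zS|^2+o(\ez^2).
\]
For $\tau\le\tau_1$, \eqref{profile} now follows from \eqref{lin5}. For $\tau\ge\tau_1$ it follows from \eqref{lin5}, \eqref{cons} and \eqref{Jac}. This proves part i) of Theorem \ref{thm1}.

\section{Proof of the instability result}\label{sU}

In this section $\partial_zR^{(1)}\not\equiv0$, so that $T_*<\infty$.

\begin{proof}[Proof of Theorem \ref{thm1} ii)]
Fix $T<T_*$ and $y$. By Wirtinger's inequality, the mean of $|\partial_\xi A(\cdot,y)|^2$ is at least $\varrho_0(y)$. So there is $s\in[e^{T/\ez^2}-2\pi,\,e^{T/\ez^2}]$ with $|\partial_\xi A(s,y)|^2\ge\varrho_0(y)$. The curve $s'\mapsto(s',0,y)$ is timelike with line element $\Omega\,ds'$. Hence $d\ge(1-o(1))s$ at the point $(s,0,y)$. By \eqref{profile},
\[
\liminf_{\ez\to0}\ \ez^{-2}\sup_{M_\ez}d^2|\mathcal K|\ge\sup_y\frac{8\varrho_0(y)}{1-T\varrho_0(y)}=\frac8{T_*-T}.
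\]
Now let $T\to T_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} iii)]
Let $0<\nu\le\nu_0/2$. Let $s_\ez$ be the supremum of the times up to which the foliation exists with $\|U\|_{H^4}<\nu$. If $s_\ez<\infty$, then Lemmas \ref{lemloc} and \ref{lemtop} show that the foliation extends past $s_\ez$ and that $\|U(s_\ez)\|_{H^4}=\nu$. Part i) gives $\liminf\ez^2\log s_\ez\ge T_*$.

Suppose that $\log s_\ez>T/\ez^2$ for some $T>T_*$ and a sequence $\ez\to0$. Fix $y$ with $T\varrho_0(y)>1$. On $[\tau_1,T/\ez^2]$ we have $m\le\nu_0$, so Lemma \ref{lemNL}, \eqref{cons} and \eqref{rhoL2} apply.

We first show that $\psi$ stays small. By \eqref{rpsi}, the pair $(\psi,p)$ solves a damped wave system with source $\frac12\varrho+O(\nu_0)(|p|+|\nabla\psi|)$, up to errors $O(\err)$. We apply the energy $E_0$ from the proof of Lemma \ref{lemlow}, with $(\psi,p)$ in place of $(q_0,q_1)$. The terms with a factor $\nu_0$ are absorbed by the damping. With \eqref{lin2} and \eqref{rhoL2} this gives
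\[
\|\psi\|_{H^1}+\|p\|\lesssim\ez^2+\sup\|\varrho\|\lesssim\ez .
\]
Since $|\nabla\psi|\lesssim1$, \eqref{gap} gives $|\psi|\lesssim\ez^{1/2}$.

At the label $y$, consider the positive quantity
\[
\Theta=e^{-4\psi}\big(1+\tfrac12h\big)^2\cJ,\qquad\Theta(\tau_1)=1+o(1).
\]
By \eqref{rh}, $\dot\psi=p$ and $\dot\cJ=h\cJ$, we have
\[
\dot\Theta=-e^{-4\psi}\big(1+\tfrac12h\big)\cJ\big(\varrho+|\hat\lambda|^2\big)+O(e^{-\tau/4}).
\]
By \eqref{cons} and \eqref{lin5}, $\cJ\varrho=\ez^2(\varrho_0(y)+o(1))$. Since $\varrho\lesssim1$, this also gives $\cJ\gtrsim\ez^2$. We integrate up to $\tau=T/\ez^2$, using $1+h/2>0$ and $\int h=\log\cJ$:
\[
0<\Theta\le1+o(1)-\ez^2(\varrho_0(y)+o(1))\Big(\frac T{\ez^2}-\tau_1+\frac12\log\cJ\Big)\le1-T\varrho_0(y)+o(1).
\]
This contradicts $T\varrho_0(y)>1$. Hence $s_\ez$ is finite for small $\ez$, and $\ez^2\log s_\ez\to T_*$.
\end{proof}

\begin{thebibliography}{99}

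\bibitem{ABWY} Andersson, L., Blue, P., Wyatt, Z., Yau, S.-T.: \textit{Global stability of spacetimes with supersymmetric compactifications.} Anal. PDE \textbf{16} (2023), 2079--2107.

\bibitem{BKM} Beale, J.T., Kato, T., Majda, A.: \textit{Remarks on the breakdown of smooth solutions for the 3-D Euler equations.} Comm. Math. Phys. \textbf{94} (1984), 61--66.

\bibitem{BLL} Bertozzi, A.L., Laurent, T., L\'eger, F.: \textit{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions.} Math. Models Methods Appl. Sci. \textbf{22} (2012), 1140005.

\bibitem{Bu} Burnett, G.A.: \textit{The high-frequency limit in general relativity.} J. Math. Phys. \textbf{30} (1989), 90--96.

\bibitem{CB} Choquet-Bruhat, Y.: \textit{Construction de solutions radiatives approch\'ees des \'equations d'Einstein.} Comm. Math. Phys. \textbf{12} (1969), 16--35.

\bibitem{Ch} Christodoulou, D.: \textit{The formation of black holes in general relativity.} European Mathematical Society, Z\"urich, 2009.

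\bibitem{Co} Corvino, J.: \textit{Scalar curvature deformation and a gluing construction for the Einstein constraint equations.} Comm. Math. Phys. \textbf{214} (2000), 137--189.

\bibitem{CM} Costabel, M., McIntosh, A.: \textit{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains.} Math. Z. \textbf{265} (2010), 297--320.

\bibitem{DMY} Dong, S., Ma, Y., Yuan, X.: \textit{Asymptotic behavior of 2D wave-Klein-Gordon coupled system under null condition.} arXiv:2202.08139.

\bibitem{Geo} Georgiev, V.: \textit{Global solution of the system of wave and Klein-Gordon equations.} Math. Z. \textbf{203} (1990), 683--698.

\bibitem{HS} Had\v zi\'c, M., Speck, J.: \textit{The global future stability of the FLRW solutions to the dust-Einstein system with a positive cosmological constant.} J. Hyperbolic Differ. Equ. \textbf{12} (2015), 87--188.

\bibitem{Ha} Hamilton, R.S.: \textit{Three-manifolds with positive Ricci curvature.} J. Differential Geom. \textbf{17} (1982), 255--306.

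\bibitem{HE} Hawking, S.W., Ellis, G.F.R.: \textit{The large scale structure of space-time.} Cambridge University Press, 1973.

\bibitem{HTY} Hou, F., Tao, F., Yin, H.: \textit{Global existence and scattering of small data smooth solutions to quasilinear wave systems on $\R^2\times\T$, II.} arXiv:2412.07463.

\bibitem{Hu} Huneau, C.: \textit{Stability of Minkowski space-time with a translation space-like Killing field.} Ann. PDE \textbf{4} (2018); arXiv:1511.07002.

\bibitem{HSW} Huneau, C., Stingo, A., Wyatt, Z.: \textit{The global stability of the Kaluza-Klein spacetime.} arXiv:2307.15267.

\bibitem{IS} Ifrim, M., Stingo, A.: \textit{Almost global well-posedness for quasilinear strongly coupled wave-Klein-Gordon systems in two space dimensions.} arXiv:1910.12673.

\bibitem{IP} Ionescu, A.D., Pausader, B.: \textit{The Einstein-Klein-Gordon coupled system: global stability of the Minkowski solution.} Ann. of Math. Studies 213, Princeton University Press, 2022.

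\bibitem{Is} Isaacson, R.A.: \textit{Gravitational radiation in the limit of high frequency. II.} Phys. Rev. \textbf{166} (1968), 1272--1280.

\bibitem{Kat} Katayama, S.: \textit{Global existence for coupled systems of nonlinear wave and Klein-Gordon equations in three space dimensions.} Math. Z. \textbf{270} (2012), 487--513.

\bibitem{LM} LeFloch, P.G., Ma, Y.: \textit{The global nonlinear stability of Minkowski space for self-gravitating massive fields.} World Scientific, 2017.

\bibitem{LR1} Luk, J., Rodnianski, I.: \textit{Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations.} Camb. J. Math. \textbf{5} (2017), 435--570.

\bibitem{LR2} Luk, J., Rodnianski, I.: \textit{High-frequency limits and null dust shell solutions to the Einstein equations.} arXiv:2009.08968.

\bibitem{Ma} Ma, Y.: \textit{Global solutions of nonlinear wave-Klein-Gordon system in two spatial dimensions: weak coupling case.} arXiv:1907.03516.

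\bibitem{MOT} Mao, Y., Oh, S.-J., Tao, Z.: \textit{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties.} arXiv:2308.13031.

\bibitem{McK} McKean, H.P.: \textit{An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature.} J. Differential Geom. \textbf{4} (1970), 359--366.

\bibitem{St} Stingo, A.: \textit{Global existence of small amplitude solutions for a model quadratic quasi-linear coupled wave-Klein-Gordon system in two space dimension, with mildly decaying Cauchy data.} arXiv:1810.10235.

\bibitem{TEP} Tolman, R.C., Ehrenfest, P., Podolsky, B.: \textit{On the gravitational field produced by light.} Phys. Rev. \textbf{37} (1931), 602--615.

\bibitem{Wa} Wang, Q.: \textit{An intrinsic hyperboloid approach for Einstein Klein-Gordon equations.} J. Differential Geom. \textbf{115} (2020), 27--109.

\bibitem{Yau} Yau, S.-T.: \textit{A general Schwarz lemma for K\"ahler manifolds.} Amer. J. Math. \textbf{100} (1978), 197--203.

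\bibitem{Zh} Zhang, Q.: \textit{Global solutions to quasilinear wave-Klein-Gordon systems in two space dimensions.} Discrete Contin. Dyn. Syst. \textbf{45} (2025), 2317--2348.

\end{thebibliography}
\end{document}
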